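\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand*{\E}{\mathcal{E}}
\renewcommand*{\H}{\mathcal{H}}
\newcommand*{\M}{\mathcal{M}}
\newcommand*{\J}{\mathcal{J}}
\newcommand*{\D}{\mathcal{D}}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\vN}{\mathcal{L}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\CH}{\mathbb{C}}
\newcommand*{\ZH}{\mathbb{Z}}
\newcommand*{\red}{\mathsf{r}}
\newcommand*{\full}{\mathsf{f}}
\newcommand*{\op}{\mathsf{op}}
\newcommand*{\bra}{\langle}
\newcommand*{\ket}{\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

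\title[Kazhdan groups and quantum groups]{The Kasparov theory of Kazhdan groups and quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kasparov theory is rigid in the presence of property (T). If a countable group, or a unimodular discrete quantum group, has an infinite subgroup with property (T), then neither its reduced nor its full $C^*$-algebra is $K$-nuclear, and both fail the universal coefficient theorem. This applies to $SL_n(\ZH)$ for all $n \geq 3$. Moreover, unital homomorphisms from these algebras for a Kazhdan group into a finite von Neumann algebra are classified up to unitary conjugacy by their $KK$-classes. \\
The proofs rest on an index which counts central vectors in Kasparov modules. With its help we also show that the $KK$-equivalence class of the reduced $C^*$-algebra of a Kazhdan group determines the Cowling-Haagerup constant, and determines the group up to countably many possibilities. As a consequence, the Kasparov category is not generated by countably many objects.
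\end{abstract}

\maketitle

\section{Introduction}

The work of Pimsner and Voiculescu \cite{PV} and of Cuntz \cite{Cuntz} shows that the full and reduced $C^*$-algebras of a free group are both $KK$-equivalent to the algebra of functions on a wedge of circles. In particular they satisfy the universal coefficient theorem (UCT) of Rosenberg and Schochet \cite{RS}. The UCT is now known for all groups with the Haagerup property \cite{HK}, \cite{Tu}. For free quantum groups it follows from the strong Baum-Connes property established by Vergnioux and Voigt \cite{VV}. In all these cases the $KK$-equivalence class of the reduced $C^*$-algebra contains no information beyond the $K$-groups. For instance, it is the same for all the free orthogonal quantum groups treated in \cite{VV}.

These results pass through $K$-amenability, which is impossible for an infinite group or quantum group with property (T). However, this only says that the map from the full to the reduced algebra is not a $KK$-equivalence. It leaves open whether the reduced algebra itself is exotic in $KK$-theory. To study this question, Skandalis introduced $K$-nuclearity, a consequence both of $K$-amenability and of the UCT, and proved that $C^*_\red(\Gamma)$ is not $K$-nuclear for lattices $\Gamma$ in $Sp(n,1)$, $n \geq 2$ \cite{Sknuc}. His argument extends to infinite hyperbolic groups with property (T). It depends on the Akemann-Ostrand property, which fails as soon as a non-amenable subgroup has infinite centraliser. The other counterexamples to the UCT known to us come from a failure of exactness, see \cite{Skexact}, \cite{HLS}. To our knowledge it has remained open whether $C^*_\red(SL_3(\ZH))$, or the reduced $C^*$-algebra of any lattice in a simple Lie group of higher rank, satisfies the UCT. The question is different from that of the bijectivity of the assembly map, which holds for cocompact lattices in $SL_3(\mathbb{R})$ \cite{Lafforgue} and has recently been disproved for general groups \cite{OAI}.

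The aim of this paper is to settle the question for all Kazhdan groups and quantum groups, and to show that $KK$-theory remembers a great deal about them. We prove that if a countable unimodular discrete quantum group has an infinite quantum subgroup with property (T), then its full and reduced $C^*$-algebras are not $K$-nuclear. The same holds for every separable unital $C^*$-algebra which contains the group algebra and to which the Haar trace extends as a trace, see theorem \ref{thmuct}. No hypothesis on centralisers, exactness or residual finiteness is needed.

Behind this lies a rigidity phenomenon. If $G$ is one of the free quantum groups in \cite{VV} and $M$ is a $\mathrm{II}_1$-factor, then the UCT and the computation of $K_0$ show that all unital $*$-homomorphisms $C^*_\full(G) \to M$ have the same $KK$-class. For a Kazhdan group or quantum group we find the opposite extreme: two such homomorphisms have the same class only if they are unitarily conjugate, see theorem \ref{thmrigid}. Similarly, if the class of such a homomorphism factors through a $C^*$-algebra $D$ in $KK$-theory, then the homomorphism itself factors approximately through matrix algebras over $D$, by completely positive maps. It follows that the Cowling-Haagerup constant of a Kazhdan group $\Lambda$ depends only on the $KK$-equivalence class of $C^*_\red(\Lambda)$, and that this class determines $\Lambda$ up to countably many possibilities. We conclude that there are $2^{\aleph_0}$ pairwise $KK$-inequivalent separable exact $C^*$-algebras with vanishing $K$-theory, and that $KK$ is not generated by countably many objects.

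The strategy is as follows. Like Skandalis, we use the Kazhdan projection in $B \otimes_{\max} B^\op$, which projects every bimodule onto its central vectors. He shows that the whole kernel of the map to the minimal tensor product acts compactly on $l^2(\Gamma)$, and this is where hyperbolicity enters. We observe that the Kazhdan projection alone is automatically locally compact on every Hilbert module over a finite von Neumann algebra. The reason is an estimate of its trace in the Jones basic construction, which amounts to Bessel's inequality. Hence the multiplicity of central vectors in a Kasparov module is a homotopy invariant index.

Several ingredients are borrowed. The use of central vectors to prove rigidity goes back to Connes, Jones and Popa \cite{Connes}, \cite{CJ}, \cite{Popa}. Theorem \ref{thmnuc} is the $K$-theoretic version of results of Bekka and Brown on nuclear $C^*$-algebras with property (T) \cite{Bekka}, \cite{Brown}. The separability argument in theorem \ref{thmcount} follows the pattern of \cite{JP}, \cite{Ozawa}, \cite{PopaICM}. We also mention that homomorphisms into $\mathrm{II}_1$-factors were recently used in \cite{GK} to give a new proof that the reduced free group $C^*$-algebras are pairwise non-isomorphic.

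Our results have no bearing on the UCT for nuclear $C^*$-algebras. We also do not decide whether $K$-nuclearity of $C^*_\red(\Gamma)$ implies $K$-amenability of $\Gamma$ in general.

The paper is arranged as follows. Section \ref{secprelim} introduces the class of $C^*$-algebras we work with. The index is constructed in section \ref{secindex} and applied to homomorphisms in section \ref{sechom}. Section \ref{secnuc} treats $K$-nuclearity and the UCT, and section \ref{secloc} contains the consequences for the structure of the Kasparov category.

A few words on notation. Inner products are linear in the second variable. Adjointable and compact operators on a Hilbert module $\E$ are denoted by $\LH(\E)$ and $\KH(\E)$. Hilbert modules are countably generated. We allow a von Neumann algebra as the second argument of $KK$, and refer to \cite{Blackadar} for Kasparov theory. By a \emph{finite von Neumann algebra} we mean one equipped with a faithful normal tracial state $\tau$, and we write $\|x\|_2 = \tau(x^*x)^{1/2}$. All groups and discrete quantum groups are countable. As in \cite{VV}, we write $\CH[\Gamma]$, $C^*_\full(\Gamma)$, $C^*_\red(\Gamma)$ and $\vN(\Gamma)$ for the group algebra and its full, reduced and von Neumann completions.

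\section{Preliminaries on property (T)} \label{secprelim}

This section fixes the form of property (T) used in the sequel and verifies it for group $C^*$-algebras.

A \emph{bimodule} over a unital $C^*$-algebra $B$ is a Hilbert space with a unital representation of $B \otimes_{\max} B^\op$, written $\eta \mapsto b \eta c$. A vector $\eta$ is \emph{central} if $b\eta = \eta b$ for all $b \in B$. The following is a finitely generated version of the strong property (T) of \cite{LN}, compare also \cite{Bekka}, \cite{Brown}.

\begin{definition}
A unital $C^*$-algebra $B$ is a Kazhdan algebra if there is a finite generating family $X$ in $B$, closed under adjoints, such that the spectrum of
$$
L_X = \sum_{x \in X} (x \otimes 1 - 1 \otimes x^\op)^*(x \otimes 1 - 1 \otimes x^\op) \in B \otimes_{\max} B^\op
$$
is contained in $\{0\} \cup [\kappa, \infty)$ for some $\kappa > 0$. The spectral projection $p_B \in B \otimes_{\max} B^\op$ of $L_X$ for $\{0\}$ is called the Kazhdan projection.
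\end{definition}

In every bimodule the kernel of $L_X$ consists precisely of the central vectors, so $p_B$ acts as the projection onto these. Kazhdan algebras are separable, and their quotients are again Kazhdan algebras.

A discrete quantum group $\Lambda$ has property (T) if every unital $*$-representation of $\CH[\Lambda]$ with almost invariant vectors has a nonzero invariant vector. Here $\eta$ is invariant if $x\eta = \epsilon(x)\eta$ for all $x$, where $\epsilon$ is the counit. Such a quantum group is unimodular and finitely generated \cite{Fima}. Genuinely quantum examples are constructed in \cite{VaVa}.

\begin{prop}
Let $\Lambda$ be a discrete group or quantum group with property (T). Then $C^*_\full(\Lambda)$ and $C^*_\red(\Lambda)$ are Kazhdan algebras.
\end{prop}

\begin{proof}
It suffices to treat $B = C^*_\full(\Lambda)$. Choose a unitary corepresentation $u = (u_{ij})$ whose family $X$ of entries is closed under adjoints and generates $\CH[\Lambda]$. Put
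$$
L = \sum_{i,j} (u_{ij} - \delta_{ij})^*(u_{ij} - \delta_{ij}) \in B.
$$
In a faithful representation of $B$, the kernel of $L$ is the space of invariant vectors. By property (T) its orthogonal complement has no almost invariant vectors. Hence $0$ is isolated in the spectrum of $L$.

Let $\H$ be a bimodule over $B$. Since $\Lambda$ is unimodular, the antipode $S$ commutes with the involution, so $\ad(x)\eta = x_{(1)} \eta S(x_{(2)})$ defines a $*$-representation of $\CH[\Lambda]$ on $\H$. We have
$$
\ad(u_{ij})\eta - \delta_{ij}\eta = \sum_k (u_{ik}\eta - \eta u_{ik}) u_{jk}^*.
$$
Unitarity of $u$ gives $\sum_j \|\sum_k \eta_k u_{jk}^*\|^2 = \sum_k \|\eta_k\|^2$ for any vectors $\eta_k \in \H$. Therefore $\bra \eta, \ad(L) \eta \ket = \bra \eta, L_X \eta \ket$ for all $\eta$, that is, $L_X$ acts as $\ad(L)$. Taking $\H$ faithful, we see that the spectrum of $L_X$ is contained in that of $L$.
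\end{proof}

\section{The Kazhdan index} \label{secindex}

In this section we construct the index on which all our results are based. Throughout, $B$ is a Kazhdan algebra, $M$ is a finite von Neumann algebra, and $\psi: B \to M$ is a unital $*$-homomorphism. We put
$$
N = \psi(B)' \cap M,
$$
and write $E_N: M \to N$ for the trace preserving conditional expectation.

We let $M$ act on $L^2(M)$ by left multiplication, and write $\rho(x)$ for right multiplication by $x \in M$. Thus $\rho(M)' = M$. Let $e_N$ be the projection onto $L^2(N)$. The basic construction
$$
\M = \rho(N)' \subset \LH(L^2(M))
$$
carries a normal semifinite faithful trace $\Tr$ with $\Tr(x e_N y) = \tau(xy)$ for $x, y \in M$, see \cite[Appendix F]{BO}. Note that $\M$ contains the commuting algebras $M$ and $\rho(\psi(B))$.

Let $\J \subset \M$ be the norm closure of the ideal of trace class elements. The group $K_0(\J)$ is generated by projections of finite trace in matrix algebras over $\M$. If $z \in N$ is a central projection, then $\rho(z)$ is central in $\M$, and the trace $\Tr(\rho(z)\,\cdot\,)$ induces a homomorphism
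$$
\Tr_z: K_0(\J) \to \mathbb{R}.
$$

By a \emph{correspondence} we mean a Hilbert space $\H$ with a normal unital right action of $M$ and a commuting representation $\pi$ of $B$, not necessarily unital. We set
$$
\H^\psi = \{\eta \in \H \mid \pi(b)\eta = \eta\psi(b) \text{ for all } b \in B\}.
$$
This is a right $N$-module. The projection $p$ onto $\H^\psi$ is the image of $p_B$ under the representation $b \otimes c^\op \mapsto (\eta \mapsto \pi(b)\eta\psi(c))$. For example, $L^2(M)$ is a correspondence with $\pi = \psi$, and $L^2(M)^\psi = L^2(N)$. The next lemma is standard.

\begin{lemma} \label{lemcentral}
Let $\H$ be a correspondence and $\eta, \eta' \in \H^\psi$. Then $\bra \eta, \eta' x \ket = \bra \eta, \eta' E_N(x) \ket$ for all $x \in M$.
\end{lemma}

\begin{proof}
There is $h \in L^1(M)$ with $\bra \eta, \eta' x \ket = \tau(hx)$. For $b \in B$ we have
$$
\bra \eta, \eta' \psi(b) x \ket = \bra \pi(b^*)\eta, \eta' x \ket = \bra \eta\psi(b^*), \eta' x \ket = \bra \eta, \eta' x \psi(b) \ket.
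$$
Hence $h$ commutes with $\psi(B)$, so that $h \in L^1(N)$ and $\tau(hx) = \tau(hE_N(x))$.
\end{proof}

Let $\E$ be a Hilbert $M$-module and $\pi: B \to \LH(\E)$ a $*$-homomorphism. Then
$$
\H_\E = \E \otimes_M L^2(M)
$$
is a correspondence. Each $\xi \in \E$ defines a bounded right $M$-linear operator $T_\xi: L^2(M) \to \H_\E$ by $T_\xi(\zeta) = \xi \otimes \zeta$, and $T_\xi^* T_\xi = \bra \xi, \xi \ket$. The following estimate is the key point of the paper.

\begin{lemma} \label{lemtrace}
Let $p$ be the projection onto $\H_\E^\psi$. For every $\xi \in \E$ the operator $T_\xi^* p T_\xi$ lies in $\M$, and
$$
\Tr(T_\xi^* p T_\xi) \leq \tau(\bra \xi, \xi \ket).
$$
\end{lemma}

\begin{proof}
As a normal right $N$-module, $\H_\E^\psi$ is isomorphic to $\bigoplus_j q_j L^2(N)$ for a family of projections $q_j \in N$. Let $\eta_j \in \H_\E^\psi$ be the vector corresponding to $q_j$ in the $j$-th summand. By lemma \ref{lemcentral},
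$$
\bra \eta_i x, \eta_j y \ket = \bra \eta_i, \eta_j E_N(yx^*) \ket = \delta_{ij}\, \tau(x^* q_j y)
$$
for all $x, y \in M$. Thus $V_j(x) = \eta_j x$ defines right $M$-linear partial isometries $V_j: L^2(M) \to \H_\E$ with $V_j^*V_j = q_j$ and mutually orthogonal ranges. The projection onto the closure of $\eta_j N$ is $V_j e_N V_j^*$, so that
$$
p = \sum_j V_j e_N V_j^*.
$$
The operators $m_j = V_j^* T_\xi$ commute with $\rho(M)$, and therefore belong to $M$. Since $\sum_j V_jV_j^* \leq 1$, we have $\sum_j m_j^* m_j \leq \bra \xi, \xi \ket$. It follows that $T_\xi^* p T_\xi = \sum_j m_j^* e_N m_j \in \M$, and by normality
$$
\Tr(T_\xi^* p T_\xi) = \sum_j \tau(m_j^* m_j) \leq \tau(\bra \xi, \xi \ket). \qedhere
$$
\end{proof}

For a projection $f \in N$ let $\psi_f: B \to M$ be the $*$-homomorphism $\psi_f(b) = f\psi(b)$.

\begin{theorem} \label{thmindex}
There is a group homomorphism $\ind: KK(B, M) \to K_0(\J)$ such that, for every central projection $z \in N$, the map $\ind_z = \Tr_z \circ \ind$ has the following properties.
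\begin{itemize}
\item[a)] $\ind_z([\psi_f]) = \tau(fz)$ for every projection $f \in N$.
\item[b)] If $x \in KK(B,M)$ is represented by a Kasparov module $(\E, \pi, F)$ with $\H_\E^\psi z = 0$, then $\ind_z(x) = 0$.
\end{itemize}
\end{theorem}

\begin{proof}
Given a Kasparov module $(\E, \pi, F)$, consider the graded Hilbert $\M$-module $\tilde{\E} = \E \otimes_M \M$. Since $\rho(\psi(B)) \subset \M$ commutes with $M$, the formula
$$
\sigma(b \otimes c^\op)(\xi \otimes a) = \pi(b)\xi \otimes \rho(\psi(c))a
$$
defines a $*$-homomorphism $\sigma: B \otimes_{\max} B^\op \to \LH(\tilde{\E})$. The operator $\tilde{F} = F \otimes 1$ commutes with the action of $B^\op$, and $\KH(\E) \otimes 1 \subset \KH(\tilde{\E})$. Hence $[\tilde{F}, \sigma(y)]$, $\sigma(y)(\tilde{F}^2 - 1)$ and $\sigma(y)(\tilde{F} - \tilde{F}^*)$ are compact for elementary tensors $y$, and by continuity for all $y \in B \otimes_{\max} B^\op$. With $P = \sigma(p_B)$ we thus obtain a Kasparov $(\CH, \M)$-module
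\begin{equation} \label{eqcycle}
(P\tilde{\E},\; P\tilde{F}P).
\end{equation}

We claim that all inner products of elements of $P\tilde{\E}$ lie in $\J$. Under the identification $\tilde{\E} \otimes_\M L^2(M) = \H_\E$, the operator $P \otimes 1$ is the projection $p$ onto $\H_\E^\psi$. So for $\xi \in \E$ we have
$$
\bra P(\xi \otimes 1), P(\xi \otimes 1) \ket = T_\xi^* p T_\xi,
$$
which belongs to $\J$ by lemma \ref{lemtrace}. The elements $P(\xi \otimes 1)$ generate $P\tilde{\E}$, and $\J$ is a closed ideal, so the claim follows by polarisation.

Consequently $P\tilde{\E}$ is a Hilbert $\J$-module, with the same compact operators as before. It is countably generated over $\J$, because $\zeta\M$ is contained in the closure of $\zeta\J$ for each of its elements $\zeta$. We may therefore regard \eqref{eqcycle} as a Kasparov $(\CH, \J)$-module, and we define $\ind(\E, \pi, F) \in K_0(\J)$ to be its Fredholm index. This is additive under direct sums.

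Now let $(\E, \pi, F)$ be a Kasparov module over $C([0,1], M)$. The same construction, with $C([0,1], \M)$ in place of $\M$, gives a Kasparov $(\CH, C([0,1], \M))$-module whose fibres are the modules \eqref{eqcycle} associated with the fibres of $\E$. Its inner products are norm continuous functions on $[0,1]$, and by the claim they take values in $\J$. So it is a Kasparov module over $C([0,1], \J)$. This shows that the index is homotopy invariant and defines a homomorphism on $KK(B,M)$.

For a), represent $[\psi_f]$ by $(M, \psi_f, 0)$. Then $\tilde{\E} = \M$ and $\H_\E^\psi = fL^2(N)$. Hence $P = fe_N$ and $\ind([\psi_f]) = [fe_N]$. Since $\rho(z)e_N = ze_N$, we get $\ind_z([\psi_f]) = \Tr(fze_N) = \tau(fz)$.

For b), note that $(P\tilde{\E}\rho(z)) \otimes_\M L^2(M) = \H_\E^\psi z = 0$. As $\M$ acts faithfully on $L^2(M)$, this means $P\tilde{\E}\rho(z) = 0$. So the index comes from the direct summand $(1 - \rho(z))\J$ of $\J$, on whose $K$-theory $\Tr_z$ vanishes.
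\end{proof}

\section{Homomorphisms into finite von Neumann algebras} \label{sechom}

We now use the index to recover a homomorphism from its $KK$-class.

\begin{theorem} \label{thmrigid}
Let $B$ be a Kazhdan algebra, $M$ a finite von Neumann algebra, and $\phi_1, \phi_2: B \to M$ unital $*$-homomorphisms. Then $[\phi_1] = [\phi_2]$ in $KK(B,M)$ if and only if there is a unitary $w \in M$ with $\phi_2(b) = w\phi_1(b)w^*$ for all $b \in B$.
\end{theorem}

\begin{proof}
Unitarily conjugate homomorphisms have the same class. Conversely, assume $[\phi_1] = [\phi_2]$. We apply section \ref{secindex} to $\psi = \phi_1 \oplus \phi_2: B \to M_2(M)$. The relative commutant $N$ contains the diagonal matrix units $f_1$ and $f_2$. The two corner embeddings $M \to M_2(M)$ are homotopic, so $[\psi_{f_1}] = [\psi_{f_2}]$. By theorem \ref{thmindex} a) we obtain $\tau(f_1z) = \tau(f_2z)$ for all central projections $z \in N$. Thus $f_1$ and $f_2$ have the same centre valued trace, and there is $v \in N$ with $v^*v = f_1$ and $vv^* = f_2$. The lower left entry of $v$ is a unitary $w \in M$ with $w\phi_1(b) = \phi_2(b)w$.
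\end{proof}

To illustrate this, let $\Lambda$ be an infinite ICC group with property (T). The embeddings $x \mapsto x \otimes 1$ and $x \mapsto 1 \otimes x$ of $C^*_\red(\Lambda)$ into the $\mathrm{II}_1$-factor $\vN(\Lambda \times \Lambda)$ are trace preserving, so they agree on $K$-theory. They are not unitarily conjugate, and hence their $KK$-classes differ.

\begin{cor}
Let $\Lambda$ be a group with property (T) and let $\Gamma$ be a group without nontrivial amenable normal subgroups. If $C^*_\red(\Lambda)$ and $C^*_\red(\Gamma)$ are homotopy equivalent, then $\vN(\Lambda) \cong \vN(\Gamma)$.
\end{cor}

\begin{proof}
Let $\phi: C^*_\red(\Lambda) \to C^*_\red(\Gamma)$ and $\chi: C^*_\red(\Gamma) \to C^*_\red(\Lambda)$ be $*$-homomorphisms such that $\chi\phi$ is homotopic to the identity. Then $\chi\phi(1) = 1$, so $\chi$ is unital. By \cite{BKKO} the algebra $C^*_\red(\Gamma)$ has a unique tracial state. Hence $\chi$ extends to a trace preserving normal embedding $\vN(\Gamma) \to \vN(\Lambda)$. By theorem \ref{thmrigid} its range contains $wC^*_\red(\Lambda)w^*$ for some unitary $w \in \vN(\Lambda)$, so it is surjective.
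\end{proof}

The next result says that a homomorphism occurs inside every Kasparov module which represents it.

\begin{theorem} \label{thmcontain}
Let $B$ be a Kazhdan algebra, $M$ a finite von Neumann algebra, and $\psi: B \to M$ a unital $*$-homomorphism. If $(\E, \pi, F)$ represents $[\psi] \in KK(B,M)$, then there is a right $M$-linear isometry
$$
V: L^2(M) \to \H_\E^{\oplus \infty}
$$
such that $\pi(b)V = V\psi(b)$ for all $b \in B$.
\end{theorem}

\begin{proof}
For every nonzero central projection $z \in N$ we have $\ind_z([\psi]) = \tau(z) > 0$, and hence $\H_\E^\psi z \neq 0$, by theorem \ref{thmindex}. So the normal right action of $N$ on $\H_\E^\psi$ is faithful. The normal state $\tau|_N$ is therefore a countable sum of vector functionals. In other words, there is $\eta \in (\H_\E^\psi)^{\oplus\infty}$ with $\bra \eta, \eta x \ket = \tau(x)$ for all $x \in N$. By lemma \ref{lemcentral} this holds for all $x \in M$. Thus $V(x) = \eta x$ defines a right $M$-linear isometry, and $\pi(b)V(x) = \eta\psi(b)x = V(\psi(b)x)$.
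\end{proof}

\section{$K$-nuclearity and the universal coefficient theorem} \label{secnuc}

In this section we show that property (T) is incompatible with $K$-nuclearity in the presence of a trace.

We recall the relevant facts from \cite{Sknuc}. A separable $C^*$-algebra $A$ is \emph{$K$-nuclear} if $1 \in KK(A,A)$ is represented by a Kasparov module $(\E, \pi, F)$ such that, for all $\xi_1, \dots, \xi_n \in \E$, the completely positive map $a \mapsto (\bra \xi_i, \pi(a)\xi_j \ket)$ from $A$ to $M_n(A)$ is nuclear. Every algebra which is $KK$-equivalent to a nuclear one is $K$-nuclear. This includes all algebras satisfying the UCT, since these are $KK$-equivalent to commutative ones. The reduced $C^*$-algebra of a $K$-amenable group is $K$-nuclear as well.

\begin{theorem} \label{thmnuc}
Let $A$ be a separable unital $K$-nuclear $C^*$-algebra with a tracial state $\tau$ and associated GNS-representation $\pi_\tau$. Let $\iota: B \to A$ be a unital $*$-homomorphism from a Kazhdan algebra. Then $\pi_\tau(\iota(B))''$ is a direct sum of matrix algebras.
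\end{theorem}

\begin{proof}
Put $M = \pi_\tau(A)''$, $\psi = \pi_\tau\iota$ and $Q = \psi(B)''$. Let $(\E, \pi, F)$ be a Kasparov module as in the definition of $K$-nuclearity, and let $\H = \E \otimes_A L^2(M)$.

The representation of the algebraic tensor product $A \odot M^\op$ on $\H$ is continuous for the minimal norm. Indeed, the vectors $\xi \otimes 1$ with $\xi \in \E$ are dense in $\H$, and their vector functionals are
$$
a \otimes x^\op \mapsto \tau(\pi_\tau(\bra \xi, \pi(a)\xi \ket)\, x).
$$
By nuclearity, each of these is a pointwise limit of a bounded net of positive functionals which factor through completely positive maps $A \otimes_{\min} M^\op \to M_n(\CH) \otimes M^\op$.

The class $[\psi]$ is represented by $(\E \otimes_A M, \pi\iota \otimes 1, F \otimes 1)$, whose associated correspondence is $\H$. By theorem \ref{thmcontain}, the representation of $B \odot M^\op$ on $L^2(M)$ is therefore continuous for the minimal norm as well.

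Let $z$ be the largest central projection of $Q$ such that $Qz$ has no finite dimensional direct summand, and assume $z \neq 0$. The subspace $L^2(Qz) \subset L^2(M)$ carries a representation of $B \otimes_{\min} (Qz)^\op$. As a bimodule over $B$ it has the nonzero central vector $z$. Hence the image of $p_B$ in $B \otimes_{\min} (Qz)^\op$ is nonzero.

Choose a faithful unital representation of $B$ on a Hilbert space $\mathcal{K}$. Then $B \otimes_{\min} (Qz)^\op$ acts faithfully on $\mathcal{K} \otimes L^2(Qz)$, so this bimodule contains a nonzero central vector. Equivalently, there is a nonzero Hilbert-Schmidt operator $T: L^2(Qz) \to \mathcal{K}$ intertwining the left actions of $B$. The compact operator $T^*T$ commutes with $Qz$. Its eigenspace for a nonzero eigenvalue is a finite dimensional normal representation of $Qz$, which contradicts the choice of $z$.
\end{proof}

\begin{theorem} \label{thmuct}
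Let $\Gamma$ be a discrete group or unimodular discrete quantum group which has an infinite (quantum) subgroup $\Lambda$ with property (T). Let $A$ be a separable unital $C^*$-algebra containing $\CH[\Gamma]$ as a unital $*$-subalgebra, such that the Haar trace extends to a tracial state on $A$. Then $A$ is not $K$-nuclear.

In particular, $C^*_\red(\Gamma)$ and $C^*_\full(\Gamma)$ are not $KK$-equivalent to any nuclear $C^*$-algebra and do not satisfy the UCT.
\end{theorem}

\begin{proof}
Suppose that $A$ is $K$-nuclear, and apply theorem \ref{thmnuc} to the canonical map $C^*_\full(\Lambda) \to A$. The Haar trace of $\Gamma$ restricts to that of $\Lambda$, so we find that $\vN(\Lambda)$ is a direct sum of matrix algebras. It is then injective, and the unimodular quantum group $\Lambda$ is amenable by \cite{Ruan}. An amenable discrete quantum group with property (T) is finite \cite{Fima}, a contradiction.
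\end{proof}

The theorem applies to $SL_n(\ZH)$ for $n \geq 3$ and to the quantum groups of \cite{VaVa}. For a group $\Gamma$ as in the theorem, it also applies to all crossed products $\Gamma \ltimes_\red C(Y)$, where $\Gamma$ acts on a compact metrisable space $Y$ with an invariant probability measure. For lattices in simple Lie groups we obtain a complete answer.

\begin{cor}
Let $\Gamma$ be a lattice in a noncompact connected simple Lie group $G$ with finite centre. The following conditions are equivalent.
\begin{itemize}
\item[a)] $C^*_\red(\Gamma)$ satisfies the UCT.
\item[b)] $C^*_\red(\Gamma)$ is $K$-nuclear.
\item[c)] $\Gamma$ is $K$-amenable.
\item[d)] $G$ is locally isomorphic to $SO(n,1)$ or $SU(n,1)$ for some $n$.
\end{itemize}
\end{cor}

\begin{proof}
Under d) the group $\Gamma$ has the Haagerup property, and a) and c) follow from \cite{HK}, \cite{Tu}. Each of a) and c) implies b). If d) fails, then $\Gamma$ is infinite and has property (T) \cite{BHV}, so b) fails by theorem \ref{thmuct}.
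\end{proof}

\section{Localising subcategories of the Kasparov category} \label{secloc}

In this final section we compare Kazhdan algebras with arbitrary separable $C^*$-algebras.

The category $KK$ of separable $C^*$-algebras is triangulated \cite{MN}. For a class $\D$ of separable $C^*$-algebras, let $\bra \D \ket$ be the localising subcategory it generates. This is the smallest full triangulated subcategory which contains $\D$ and is closed under $KK$-equivalence and countable direct sums. The algebras satisfying the UCT are those in $\bra \CH \ket$.

Call a $C^*$-algebra \emph{$\D$-elementary} if it is a finite direct sum of algebras $M_n(D)$ with $D \in \D$. Let $\F(\D)$ be the class of separable $C^*$-algebras $A$ such that $\id_A$ is a point-norm limit of compositions $A \to C \to A$ of completely positive contractions, with $C$ a $\D$-elementary algebra.

\begin{lemma} \label{lemloc}
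Every algebra in $\bra \D \ket$ is $KK$-equivalent to an algebra in $\F(\D)$.
\end{lemma}

\begin{proof}
The class $\F(\D)$ contains $\D$. It is closed under countable direct sums, and under tensor products with separable nuclear $C^*$-algebras, in particular with $C_0(\mathbb{R})$ and with the compact operators $\KH$.

Let $0 \to I \to A \to A/I \to 0$ be an extension with quotient map $q$ and a completely positive contractive section $s$. We claim that $A \in \F(\D)$ if $I$ and $A/I$ are in $\F(\D)$. Choose a quasicentral approximate unit $(e_k)$ of $I$, and define completely positive contractions $\alpha_l: A \to I \oplus A/I$ and $\beta_k: I \oplus A/I \to A$ by
\begin{align*}
\alpha_l(a) &= (e_l^{1/2} a e_l^{1/2},\, q(a)), \\
\beta_k(x, y) &= e_k^{1/2} x e_k^{1/2} + (1 - e_k)^{1/2} s(y) (1 - e_k)^{1/2}.
\end{align*}
Since $s(q(a)) - a \in I$, we have $\lim_k \lim_l \beta_k\alpha_l(a) = a$ for all $a \in A$. This proves the claim.

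Every element of $KK_1(A_1, A_2)$ is the class of such an extension of $A_1$ by $A_2 \otimes \KH$ \cite[Section 17.6]{Blackadar}, and the extension gives rise to an exact triangle \cite{MN}. Together with Bott periodicity, this shows that the algebras which are $KK$-equivalent to a member of $\F(\D)$ form a localising subcategory.
\end{proof}

\begin{theorem} \label{thmfactor}
Let $B$ be a Kazhdan algebra, $M$ a finite von Neumann algebra, and $\psi: B \to M$ a unital $*$-homomorphism. Assume that $[\psi] = x \otimes_D y$ with $D \in \bra \D \ket$, $x \in KK(B,D)$ and $y \in KK(D,M)$. This holds in particular if $B \in \bra \D \ket$.

Then for every finite set $Y \subset B$ and every $\varepsilon > 0$ there are a $\D$-elementary algebra $C$ and completely positive contractions $\alpha: B \to C$ and $\beta: C \to M$ such that
$$
\|\beta\alpha(b) - \psi(b)\|_2 < \varepsilon \qquad \text{for all } b \in Y.
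$$
\end{theorem}

\begin{proof}
By lemma \ref{lemloc} we may assume $D \in \F(\D)$. Then $M_n(D) \in \F(\D)$, so it suffices to find such a factorisation through $M_n(D)$ for some $n$.

Represent $x$ and $y$ by Kasparov modules $(\E_1, \pi_1, F_1)$ and $(\E_2, \pi_2, F_2)$. Their product $[\psi]$ is represented by a Kasparov module on $\E_1 \otimes_D \E_2$, with $B$ acting by $\pi_1 \otimes 1$. Theorem \ref{thmcontain} provides a right $M$-linear isometry
$$
V: L^2(M) \to \E_1 \otimes_D \H_{\E_2}^{\oplus\infty}
$$
with $V^*(\pi_1(b) \otimes 1)V = \psi(b)$.

We now disregard the gradings. By the stabilisation theorem, $\E_1$ is a direct summand of $l^2(D)$. We extend $\pi_1$ by zero to $l^2(D)$, and view $V$ as an isometry into $\mathcal{K} = l^2(D) \otimes_D \H_{\E_2}^{\oplus\infty}$. The algebra $\KH(l^2(D)) = D \otimes \KH$ acts nondegenerately on $\mathcal{K}$ and commutes with the right action of $M$. So
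$$
\beta(a) = V^*(a \otimes 1)V
$$
defines a completely positive contraction $\beta: D \otimes \KH \to \rho(M)' = M$.

Choose an approximate unit of $D \otimes \KH$ consisting of positive contractions $k_n \in M_n(D)$, and put $\alpha_n(b) = k_n\pi_1(b)k_n \in M_n(D)$. Since $k_n \otimes 1 \to 1$ strongly on $\mathcal{K}$, we have $\beta\alpha_n(b) \to \psi(b)$ strongly for every $b \in B$.
\end{proof}

Theorem \ref{thmfactor} turns finite dimensional approximation properties into $KK$-invariants. For a $C^*$-algebra $D$, let $c(D) \in [1, \infty]$ be the infimum of all $c$ such that $\id_D$ is a point-norm limit of finite rank maps of completely bounded norm at most $c$. For a group $\Lambda$, the Cowling-Haagerup constant $c(\Lambda)$ is the infimum of all $c$ such that the constant function $1$ is a pointwise limit of finitely supported Herz-Schur multipliers of norm at most $c$. A theorem of Haagerup states that $c(\Lambda) = c(C^*_\red(\Lambda))$, see \cite[Section 12.3]{BO}. We adapt the averaging argument from its proof.

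\begin{theorem} \label{thmcbap}
Let $\Lambda$ be a group with property (T). If $C^*_\red(\Lambda) \in \bra \D \ket$, then $c(\Lambda) \leq \sup_{D \in \D} c(D)$. In particular, two groups with property (T) whose reduced $C^*$-algebras are $KK$-equivalent have the same Cowling-Haagerup constant.
\end{theorem}

\begin{proof}
Let $c > \sup_{D \in \D} c(D)$. Every $\D$-elementary algebra $C$ satisfies $c(C) < c$. Apply theorem \ref{thmfactor} to the inclusion $C^*_\red(\Lambda) \to \vN(\Lambda)$, and insert finite rank maps on $C$. We obtain finite rank maps $\theta_i: C^*_\red(\Lambda) \to \vN(\Lambda)$ with $\|\theta_i\|_{cb} \leq c$ and $\|\theta_i(\lambda_g) - \lambda_g\|_2 \to 0$ for all $g \in \Lambda$, where $\lambda$ is the regular representation.

The functions $\varphi_i(g) = \tau(\theta_i(\lambda_g)\lambda_g^*)$ converge pointwise to $1$. Since
$$
\varphi_i(st^{-1}) = \bra \delta_s, \theta_i(\lambda_s\lambda_t^*)\delta_t \ket,
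$$
the factorisation theorem for completely bounded maps shows that $\varphi_i$ is a Herz-Schur multiplier of norm at most $c$. Moreover $\varphi_i \in l^2(\Lambda)$, because $\theta_i$ has finite rank. The $l^2$-norm dominates the Herz-Schur norm, so $\varphi_i$ is a norm limit of finitely supported multipliers. Hence $c(\Lambda) \leq c$.
\end{proof}

A lattice in $Sp(n,1)$, $n \geq 2$, has constant $2n - 1$ \cite{CH}, and $c(SL_3(\ZH)) = \infty$ \cite{Haagerup}. So the reduced $C^*$-algebra of a lattice in $Sp(n+1,1)$ does not lie in the localising subcategory generated by those of all lattices in $Sp(n,1)$. Likewise, $C^*_\red(SL_3(\ZH))$ is not $KK$-equivalent to any $C^*$-algebra with the completely bounded approximation property.

\begin{theorem} \label{thmcount}
Let $D$ be a separable $C^*$-algebra.
\begin{itemize}
\item[a)] A group $\Lambda$ with property (T) has only countably many normal subgroups $H$ such that $C^*_\red(\Lambda/H) \in \bra D \ket$.
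\item[b)] Up to isomorphism, only countably many groups with property (T) have their reduced $C^*$-algebra in $\bra D \ket$.
\end{itemize}
\end{theorem}

\begin{proof}
a) By property (T) there are a finite set $Y \subset \Lambda$ containing the identity and $0 < \varepsilon < 1/4$ with the following property: every positive definite function $\varphi$ with $|\varphi - 1| < 2\varepsilon$ on $Y$ satisfies $|\varphi - 1| < 1/2$ on all of $\Lambda$.

Write $\lambda^H$ for the regular representation of $\Lambda/H$, viewed as a representation of $\Lambda$. Every $\{D\}$-elementary algebra is a block diagonal subalgebra of some $M_n(D)$, and is the range of a conditional expectation. So for each $H$ as in the statement, theorem \ref{thmfactor} gives $n_H \in \mathbb{N}$ and completely positive contractions
$$
\alpha_H: C^*_\red(\Lambda/H) \to M_{n_H}(D), \qquad \beta_H: M_{n_H}(D) \to \vN(\Lambda/H)
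$$
such that $\|\beta_H\alpha_H(\lambda^H_g) - \lambda^H_g\|_2 < \varepsilon$ for $g \in Y$.

Suppose that there are uncountably many such $H$. As $D$ is separable, we find $H \neq K$ among them with $n_H = n_K$ and
$$
\|\alpha_H(\lambda^H_g) - \alpha_K(\lambda^K_g)\| < \varepsilon \qquad \text{for all } g \in Y.
$$
By symmetry we may assume that there is $h \in H \setminus K$. The completely positive map $\theta = \beta_K\alpha_H$ satisfies $\|\theta(\lambda^H_g) - \lambda^K_g\|_2 < 2\varepsilon$ for $g \in Y$. Hence the positive definite function
$$
\varphi(g) = \tau\big(\theta(\lambda^H_g)(\lambda^K_g)^*\big)
$$
satisfies $|\varphi - 1| < 2\varepsilon$ on $Y$, and therefore $|\varphi(h)| > 1/2$. On the other hand, $\lambda^H_h = 1$ and $\tau(\lambda^K_h) = 0$, so that $|\varphi(h)| \leq \|\theta(1) - 1\|_2 < 2\varepsilon < 1/2$. This is a contradiction.

b) By a theorem of Shalom, every group with property (T) is a quotient of a finitely presented group with property (T), see \cite[Section 3.4]{BHV}. There are only countably many finitely presented groups, so the claim follows from a).
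\end{proof}

\begin{cor}
No countable family of separable $C^*$-algebras generates $KK$ as a localising subcategory. Moreover, there are $2^{\aleph_0}$ pairwise $KK$-inequivalent separable exact $C^*$-algebras with vanishing $K$-theory.
\end{cor}

\begin{proof}
We use a group of the type considered in \cite{Cornulier}. Let $R = \mathbb{F}_p[t]$ for a prime $p$, and let $\Lambda \subset SL_5(R)$ consist of all block matrices
$$
\begin{pmatrix} 1 & * & * \\ 0 & g & * \\ 0 & 0 & 1 \end{pmatrix}, \qquad g \in SL_3(R).
$$
The upper right corner is a central subgroup $Z \cong R$. The quotient $\Lambda/Z = SL_3(R) \ltimes (R^3 \oplus R^3)$ is a lattice in the corresponding group over the local field $\mathbb{F}_p((t^{-1}))$, and has property (T). Since $\Lambda$ is perfect, it has property (T) by Serre's theorem on central extensions. For these facts see \cite[Chapter 1]{BHV}.

The infinite dimensional $\mathbb{F}_p$-vector space $Z$ has $2^{\aleph_0}$ subgroups $H$, all normal in $\Lambda$. By theorem \ref{thmcount} a), only countably many of the algebras $A_H = C^*_\red(\Lambda/H)$ lie in any given category $\bra D \ket$. A countable family generates the same localising subcategory as its direct sum, so the first assertion follows.

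Each $\Lambda/H$ is an extension of the linear group $SL_3(R)$ by a nilpotent group. Hence $A_H$ is exact, by \cite{GHW} and the permanence of exactness under group extensions \cite[Chapter 5]{BO}. Choose an algebra $P_H \in \bra \CH \ket$ and an element of $KK(P_H, A_H)$ inducing an isomorphism in $K$-theory \cite{RS}, and let $C_H$ be its cone. Then $K_*(C_H) = 0$. By lemma \ref{lemloc} we may take $C_H$ in $\F(\{\CH, A_H\})$. The identity of $C_H$ then factors approximately through exact algebras by completely positive contractions, so $C_H$ is exact.

Finally, $A_H \in \bra \CH \oplus C_H \ket$. By theorem \ref{thmcount} a), each $KK$-equivalence class therefore contains $C_H$ for at most countably many $H$. So the algebras $C_H$ fall into $2^{\aleph_0}$ classes.
\end{proof}

\end{document}
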